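\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bOh}{\mathbf{0}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Tangent flows at Lagrangian neck pinches]{A short proof of uniqueness of tangent flows at Lagrangian neck pinches}
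\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a zero Maslov Lagrangian mean curvature flow in a compact Calabi--Yau surface, with a singularity at which some tangent flow consists of two transverse planes. Lotay, Schulze and Sz\'ekelyhidi proved, for rational Lagrangians, that there is then no other tangent flow. We give a short proof of their theorem, based on a single almost monotone Gaussian integral. The proof does not use rationality. It allows any number of pairwise transverse planes, with any multiplicities, as long as each plane carries a single orientation.
\end{abstract}

\maketitle

\section{Introduction}

Mean curvature flow in a Calabi--Yau manifold takes Lagrangians to Lagrangians~\cite{Smo96}, and the programme of Thomas--Yau~\cite{TY02} and Joyce~\cite{Joyce15} proposes to use it to find special Lagrangians. This requires an understanding of the finite time singularities, which by Neves~\cite{Neves13} cannot be avoided. For zero Maslov surfaces the tangent flows are static unions of planes~\cite{Neves07}. The basic case is the neck pinch, where there are two transverse planes, and Sz\'ekelyhidi~\cite{Sz26} has shown that it does occur in compact Calabi--Yau surfaces.

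The analysis of neck pinches rests on the theorem of Lotay--Schulze--Sz\'ekelyhidi \cite[Theorem 1.1]{LSS} that the two planes do not depend on the sequence of rescalings. The purpose of this paper is to give a short proof of that theorem, in the following more general form. Lagrangians are allowed to be immersed.

\begin{thm}\label{thm:main}
Let $L_t$, $t\in[0,T)$ with $T<\infty$, be a smooth mean curvature flow of closed, zero Maslov Lagrangians in a compact Calabi--Yau surface $X$, and let $\bx_T\in X$. If one tangent flow at $(\bx_T,T)$ is a finite union of pairwise transverse planes of multiplicity one, then it is the only tangent flow at $(\bx_T,T)$.
\end{thm}

The theorem of \cite{LSS} is the case of two planes and a rational Lagrangian. Our argument also allows higher multiplicity. Write $M_\tau$ for the dilation of $L_{T-e^{-\tau}}$ about $\bx_T$ by the factor $e^{\tau/2}$ (see Section~\ref{sec:flow}).

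\begin{thm}\label{thm:mult}
Let $L_t$ be a flow as in Theorem~\ref{thm:main}, and let $\bx_T\in X$. Suppose that for some sequence $\tau_n\to\infty$ we have
\begin{equation}\label{eq:hyp}
M_{\tau_n}\to m_1P_1+\dots+m_kP_k\quad\text{as oriented varifolds},
\end{equation}
where the $P_j\subset T_{\bx_T}X$ are pairwise transverse oriented planes through the origin and the $m_j$ are positive integers. Then every tangent flow at $(\bx_T,T)$ is the static flow $\sum m_jP_j$.
\end{thm}

In particular special Lagrangian tangent flows are unique, whatever their multiplicities.

\begin{cor}\label{cor:SL}
Suppose that one tangent flow at $(\bx_T,T)$ is a finite union of planes with multiplicities. Suppose also that the Lagrangian angle $\theta$ satisfies $\int_{M_\tau}|e^{i\theta}-e^{i\theta_0}|^2e^{-|\bx|^2/4}\to0$ along some sequence $\tau\to\infty$, for a constant $\theta_0$. Then the tangent flow is unique.
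\end{cor}

These results also hold for noncompact flows in $\CC^2$ with bounded area ratios and bounded angle; see Section~\ref{sec:C2}. We do not treat planes that meet along a line, nor the further results of \cite{LSS} on Lawlor necks and on continuing the flow.

The proof in \cite{LSS} proceeds by linearization. The flow is written as a graph over large annuli, and a non-concentration estimate is used to extract solutions of the drift heat equation on the punctured planes. Three-annulus lemmas then lead to a decay estimate, which is iterated. A static mode that separates the two Lagrangian angles has to be handled using a primitive of the Liouville form, and this is where rationality enters. Li--Sz\'ekelyhidi \cite[Theorem 8]{LS24} extended this scheme to multiplicity one special Lagrangian unions of any number of planes, for exact flows in $\CC^2$. Two transverse planes with distinct angles are treated for closed rational flows by Chang--Qiu--Zhang \cite[Corollary 4.13]{CQZ}. Uniqueness is also known when the mean curvature stays bounded~\cite{Ghosh}, but that hypothesis fails at nondegenerate neck pinches~\cite{LO26}.

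The proof given here does not linearize the flow, and it uses no information about the size, shape or topology of the neck. All of its main estimates are integrations by parts on a single time slice.

\subsection{Outline}
The monotonicity formula and the heat equation for $\theta$ show that
\[
\int_{M_\tau}\big(|\bH|^2+|\bx^\perp|^2\big)e^{-|\bx|^2/4}
\]
is integrable in $\tau$. The usual obstacle to uniqueness is that the rescaled flow moves with speed comparable to the square root of this quantity. We get around it by finding a measure of distance to the planes whose growth is bounded by the quantity itself.

A Lagrangian plane in $\CC^2$ can move in two ways: by a scalar $e^{i\alpha}$, which changes its angle, or by an element of $SU(2)$. The first motion is harmless, since the limiting angles do not depend on the sequence of rescalings. This fact and the integrability above are due to Neves~\cite{Neves07}, and we reprove them in Section~\ref{sec:prelim}. In Section~\ref{sec:dist} we define an integral $\Phi(\tau)\geq0$ which detects the second motion. In Section~\ref{sec:mono} we differentiate it. The only terms in $\Phi'$ that are not visibly quadratic are torques, that is, first variations of the Gaussian area along localized rotations $\psi K\bx$ with $K\in\su$. The key point, Proposition~\ref{prop:torque}, is that these are quadratic too. The reason is that $K\bx$ is Hamiltonian for each hyperk\"ahler rotation of the symplectic form, which turns the torque into the integral of a Jacobian. The theorems follow in Section~\ref{sec:unique}. We work in a compact ambient space from the start.

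Several ingredients are borrowed. Hyperk\"ahler rotation is used, in a different way, in \cite{LSS}, and we handle the ambient space as in \cite{White05,LSS}. The functions $q_K$ in Section~\ref{sec:mono} are the components of a Hopf projection, for a complex structure that varies with $\theta$. The idea of proving uniqueness by controlling a Hopf projection through the monotonicity formula is found in the work of Pumberger--Rivi\`ere~\cite{PR} on calibrated $2$-cycles. Balancing formulae for Killing fields appear in Korevaar--Kusner--Solomon~\cite{KKS}, and with weights in \cite{ES}. Lemma~\ref{lem:clear} is a form of Brakke's clearing out lemma~\cite{Brakke}, and the use of $\bx^\perp$ to exclude concentration in Lemma~\ref{lem:hardy} is in the spirit of Simon~\cite{Simon93}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lagrangians in \texorpdfstring{$\CC^2$}{C2}}\label{sec:linear}
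Let $\ip{\cdot}{\cdot}$ be the real inner product on $\CC^2$ and let $\Omega=\rd z_1\wedge\rd z_2$. On any oriented $2$-plane we write $e_1,e_2$ for an oriented orthonormal basis and $R$ for the rotation with $Re_1=e_2$, $Re_2=-e_1$. An oriented Lagrangian plane has \emph{angle} $\theta$ if $\Omega(e_1,e_2)=e^{i\theta}$.

For $\theta\in\RR$ the antilinear map $J_\theta(z_1,z_2)=e^{i\theta}(-\bar z_2,\bar z_1)$ is an orthogonal complex structure, characterized by
\begin{equation}\label{eq:Jtheta}
\ip{J_\theta\xi}{\xi'}=\mathrm{Re}\big(e^{-i\theta}\Omega(\xi,\xi')\big).
\end{equation}
On a Lagrangian plane of angle $\theta$ we have $\ip{J_\theta e_1}{e_2}=1$, so $J_\theta=R$ there.

Since $SU(2)$ preserves $\Omega$ and the metric, each $K\in\su$ is skew and commutes with every $J_\theta$. Hence
\begin{equation}\label{eq:sym}
\ip{K\xi}{J_\theta\xi'}=\ip{K\xi'}{J_\theta\xi}.
\end{equation}
Fix a basis $K_1,K_2,K_3$ of $\su$ satisfying the quaternion relations. A product of two elements of $\su$ lies in $\RR\,\mathrm{Id}\oplus\su$, and the vectors $\bx,K_1\bx,K_2\bx,K_3\bx$ are orthogonal and of equal length. As $J_\theta\bx\perp\bx$, it follows that
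\begin{equation}\label{eq:expand}
|\bx|^2J_\theta\bx=\sum_{a=1}^3\ip{K_a\bx}{J_\theta\bx}K_a\bx\qquad\text{for }\bx\in\CC^2 .
\end{equation}

\begin{lemma}\label{lem:plane}
Let $P$ be an oriented Lagrangian plane of angle $\theta_P$, and let $A$ be the complex linear extension of its rotation $R$. Then $A\in\su$, and $A\bx=J_\theta\bx$ if and only if $\bx\in e^{i(\theta-\theta_P)/2}P$.
\end{lemma}

\begin{proof}
In the unitary basis $e_1,e_2$ the matrix of $A$ is real and skew, so $A\in\su$. Let $2\alpha=\theta-\theta_P$ and write $\bx=e^{i\alpha}(\xi+i\xi')$ with $\xi,\xi'\in P$. Then $A\bx=e^{i\alpha}(R\xi+iR\xi')$, while $J_\theta\bx=e^{2i\alpha}J_{\theta_P}\bx=e^{i\alpha}(R\xi-iR\xi')$. These agree exactly when $\xi'=0$.
\end{proof}

\subsection{Lagrangian mean curvature flow}\label{sec:flow}
Let $L_t\subset X$ be a flow as in Theorem~\ref{thm:main}. Integrals and areas are computed on the domain of the immersion, so they count multiplicity. The zero Maslov condition means that the normalized holomorphic volume form restricts to $e^{i\theta}\rd A$ for a real function $\theta$. The mean curvature vector in $X$ is then $J\nabla\theta$, and we can choose $\theta$ so that $\partial_t\theta=\Delta\theta$ \cite{Smo96,TY02}. In particular $\theta$ is uniformly bounded.

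Embed $X$ isometrically in $\RR^N$, translate $(\bx_T,T)$ to $(\bOh,0)$, and identify $T_{\bOh}X$ with the standard $\CC^2$. Let $\Pi:\RR^N\to\CC^2$ be the orthogonal projection. We extend $J_\theta$ and the elements of $\su$ by zero on $\ker\Pi$. They remain skew, and \eqref{eq:sym} remains true.

In $\RR^N$ the velocity of $L_t$ differs from its Euclidean mean curvature by a bounded normal vector. Huisken's monotonicity formula \cite{Huisken}, \cite[Section 4]{White05} then says that
\begin{equation}\label{eq:Huisken}
\frac{e^{C(t_0-t)}}{4\pi(t_0-t)}\int_{L_t}e^{-|\bx-\by|^2/4(t_0-t)}\quad\text{is non-increasing for }t<\min(t_0,0),
\end{equation}
with $C$ independent of $\by$ and $t_0$.

The \emph{rescaled flow} is $M_\tau=e^{\tau/2}L_{-e^{-\tau}}$, which we consider for large $\tau$ only. Let $\bH$ be its mean curvature vector in $\RR^N$, split the position vector as $\bx=\bx^\top+\bx^\perp$, and set
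\[
r=|\bx|,\qquad \rho=e^{-r^2/4},\qquad \eps=e^{-\tau/2},\qquad \phi=\bH+\tfrac12\bx^\perp .
\]
Constants $C$, and those implicit in $O(\cdot)$, never depend on $\tau$. We write $D$ for the derivative in $\RR^N$ and $\nabla$ for the gradient on $M_\tau$.

We parametrize $M_\tau$ so that its velocity $\bv$ is normal. Then for a normal vector $\nu$ with $|\nu|\leq C\eps$ we have
\begin{equation}\label{eq:flow}
\bv=\phi+\nu,\qquad|\nabla\theta|=|\bH+\nu|,\qquad\partial_\tau\theta=\Delta\theta-\tfrac12\ip{\bx}{\nabla\theta}.
\end{equation}
From \eqref{eq:Huisken} we get the area ratio bound $\cH^2(M_\tau\cap B_s(\by))\leq Cs^2$ for all $\by$ and $s$. So for each $m\geq0$ the integrals $\int_{M_\tau}r^m\rho$ are bounded, with uniformly small tails.

The curvature of $X$ otherwise enters only through the estimates
\begin{equation}\label{eq:ambient}
|\bx-\Pi\bx|\leq C\eps r^2,\qquad|R\xi-J_\theta\xi|\leq C\eps r|\xi|\quad\text{for }\xi\in T_\bx M_\tau,
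\end{equation}
where $\theta$ is the angle of $M_\tau$ at the point in question. The first is the rescaling of the bound $|\by-\Pi\by|\leq C|\by|^2$ on $X$. For the second, define $J_\theta(\by)$ on each $T_\by X$ by \eqref{eq:Jtheta} and extend it by zero. It equals $R$ on Lagrangian planes of angle $\theta$ in $T_\by X$, and $|J_\theta(\by)-J_\theta(\bOh)|\leq C|\by|$.

A \emph{tangent flow} is a limit, as Brakke flows for $t<0$, of $\lambda_nL_{\lambda_n^{-2}t}$ with $\lambda_n\to\infty$. The following standard facts will be used in Section~\ref{sec:unique} only.
\begin{itemize}
\item[(T1)] Every sequence $\lambda_n\to\infty$ has a subsequence along which the rescalings converge to a tangent flow $\mu_t$, as measures for each $t<0$. For almost every $t$ a further subsequence converges as varifolds. The slice $\mu_t$ is the dilation of $\mu_{-1}$ by $\sqrt{-t}$, and $\mu_{-1}$ is an integral varifold with $\bH=-\frac12\bx^\perp$. See \cite{Ilmanen,White97}.
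\item[(T2)] Near a spacetime point where a tangent flow is a static plane of multiplicity one, the convergence is smooth and single-sheeted \cite{White05}.
\end{itemize}

\subsection{The energy}
The first variation of the Gaussian area gives two formulae. For a Lipschitz map $Y:M_\tau\to\RR^N$ and a smooth function $f$ along the flow,
\begin{gather}
\int_{M_\tau}\big(\Div_{M_\tau}Y-\tfrac12\ip{\bx}{Y}+\ip{\phi}{Y}\big)\rho=0,\label{eq:div}\\
\frac{d}{d\tau}\int_{M_\tau}f\rho=\int_{M_\tau}\big(\partial_\tau f-f\ip{\bv}{\phi}\big)\rho.\label{eq:ddt}
\end{gather}
Note that $\ip{\bv}{\phi}\geq\frac12|\phi|^2-C\eps^2$.

\begin{definition}
The \emph{energy} of $M_\tau$ is
\[
\cE(\tau)=\eps+\int_{M_\tau}\big(|\bH|^2+|\bx^\perp|^2\big)\rho .
\]
By \eqref{eq:flow} we have $\int_{M_\tau}(|\phi|^2+|\bv|^2+|\nabla\theta|^2)\rho\leq C\cE$.
\end{definition}

\begin{lemma}[cf.\ Neves~\cite{Neves07}]\label{lem:energy}
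We have $\int^\infty\cE\,d\tau<\infty$. For each smooth $f:\RR\to\RR$, the integral $\int_{M_\tau}f(\theta)\rho$ has a limit as $\tau\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:flow}, \eqref{eq:ddt} and an integration by parts,
\begin{equation}\label{eq:ftheta}
\frac{d}{d\tau}\int_{M_\tau}f(\theta)\rho=-\int_{M_\tau}\big(f''(\theta)|\nabla\theta|^2+f(\theta)\ip{\bv}{\phi}\big)\rho .
\end{equation}
For $f=1+\theta^2$ the right side is at most $C\eps^2-\int_{M_\tau}(2|\nabla\theta|^2+\frac12|\phi|^2)\rho$, so the last integral is integrable in $\tau$. Since $|\bH|\leq|\nabla\theta|+C\eps$ and $\bx^\perp=2(\phi-\bH)$, so is $\cE$. For general $f$ the right side of \eqref{eq:ftheta} is $O(\cE)$, because $\theta$ is bounded.
\end{proof}

\section{Distance to the planes}\label{sec:dist}

\subsection{Set-up}
In this section and the next we assume \eqref{eq:hyp}. It means that
\[
\int_{M_{\tau_n}}F(\bx,T_\bx M_{\tau_n})\to\sum_jm_j\int_{P_j}F(\bx,P_j)
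\]
for every continuous, compactly supported function $F$ of a point and an oriented $2$-plane. By the area ratio bound this extends to continuous $F=O((1+r^2)\rho)$. The $P_j$ are Lagrangian, being limits of Lagrangian planes. Let $\theta_j$ be the angle of $P_j$, let $A_j\in\su$ be given by Lemma~\ref{lem:plane}, and let $V=P_1\cup\dots\cup P_k$.

The $P_j$ meet one another only at $\bOh$, and a plane $e^{i\alpha}P_j$ either equals $P_j$ or meets it only at $\bOh$. We can therefore fix smooth functions $\chi_1,\dots,\chi_k,u:\RR^N\setminus\{\bOh\}\to[0,1]$, homogeneous of degree zero, such that
\begin{itemize}
\item the $\chi_j$ have disjoint supports, and $\chi_j=1$ near $P_j\setminus\{\bOh\}$;
\item $\chi_j=0$ on each of the planes $e^{i(\theta_l-\theta_j)/2}P_j$, $1\leq l\leq k$, that differs from $P_j$;
\item $u=0$ near $V\setminus\{\bOh\}$, and $u=1$ on the support of each $D\chi_j$.
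\end{itemize}
In particular $|D\chi_j|\leq Cu/r$. We say that \emph{Condition} \eqref{cond} holds at time $\tau$ if
\begin{equation}\tag{$\ast$}\label{cond}
u=0\quad\text{on }M_\tau\cap\{1\leq r\leq3\}.
\end{equation}
This only asks that, in one fixed annulus, $M_\tau$ lies in a fixed neighbourhood of $V$.

\begin{definition}
Let $Z(\bx)=\sum_j\chi_j(\bx)A_j\bx$, with $Z(\bOh)=\bOh$, and define
\[
\Phi(\tau)=\int_{M_\tau}\big(r^2-\ip{Z}{R\bx^\top}\big)\rho .
\]
\end{definition}

Since $|Z|\leq r$, we have
\begin{equation}\label{eq:positive}
2\big(r^2-\ip{Z}{R\bx^\top}\big)\geq|Z-R\bx^\top|^2+|\bx^\perp|^2,
\end{equation}
so $\Phi\geq0$. The integrand vanishes on each oriented plane $P_j$, so \eqref{eq:hyp} gives
\begin{equation}\label{eq:start}
\Phi(\tau_n)\to0 .
\end{equation}

\subsection{Closeness to the planes}
We first show that $M_\tau$ is close to $V$ when $\Phi$ is small.

\begin{lemma}\label{lem:mass}
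For each compact $S\subset\RR^N\setminus V$ there is a constant $C_S$ such that
\[
\cH^2(M_\tau\cap S)\leq C_S\Phi(\tau)+o(1)\quad\text{as }\tau\to\infty .
\]
\end{lemma}

\begin{proof}
Let $f(\theta)=\prod_l(1-\cos(\theta-\theta_l))$. By \eqref{eq:hyp}, $\int_{M_\tau}f(\theta)\rho$ tends to zero along $\tau_n$. By Lemma~\ref{lem:energy} it tends to zero as $\tau\to\infty$. Consider the function
\[
W(\bx,\theta)=|Z-J_\theta\bx|^2+|\bx-\Pi\bx|^2+f(\theta),
\]
which is continuous, and periodic in $\theta$. By \eqref{eq:ambient} and \eqref{eq:positive} we have $\int_{M_\tau}W\rho\leq C\Phi+o(1)$. So it is enough to show that $W>0$ when $\bx\notin V$.

Suppose that $W(\bx,\theta)=0$ and $\bx\neq\bOh$. Then $\bx\in\CC^2$ and $Z=J_{\theta_l}\bx$ for some $l$. Thus $|Z|=r$, so $\chi_j(\bx)=1$ for some $j$, and $A_j\bx=J_{\theta_l}\bx$. By Lemma~\ref{lem:plane} the point $\bx$ lies in $e^{i(\theta_l-\theta_j)/2}P_j$. By the choice of $\chi_j$ this plane is $P_j$.
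\end{proof}

\begin{lemma}\label{lem:clear}
There are $c_0>0$ and $s_0\in(0,\frac12]$ such that, if $\tau$ is large and $\Phi(\tau)\leq c_0$, then Condition \eqref{cond} holds at all times in $[\tau+s_0,\tau+2s_0]$.
\end{lemma}

\begin{proof}
The compact set $S_0=\supp u\cap\{\frac12\leq r\leq3\}$ is disjoint from $V$, and so is its closed $\kappa$-neighbourhood $S$ for some $\kappa>0$. Suppose that \eqref{cond} fails at time $\tau+s$, where $s\in[s_0,2s_0]$. Then there is $\by\in M_{\tau+s}$ with $\by'=e^{-s/2}\by\in S_0$. Apply \eqref{eq:Huisken} centred at the point of the unrescaled flow corresponding to $\by$, where the Gaussian density is at least one. With $b=1-e^{-s}$ we get, for large $\tau$,
\[
\frac12\leq\frac1{4\pi b}\int_{M_\tau}e^{-|\bx-\by'|^2/4b}\leq\frac{\cH^2(M_\tau\cap S)}{4\pi b}+Ce^{-\kappa^2/8b}.
\]
Here we used the area ratio bound outside $B_\kappa(\by')$. Since $b\leq2s_0$, we can fix $s_0$ so that the last term is at most $\frac14$. Then $\cH^2(M_\tau\cap S)\geq\pi(1-e^{-s_0})$. This contradicts Lemma~\ref{lem:mass} if $c_0$ is small and $\tau$ is large.
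\end{proof}

\subsection{A Hardy inequality}
The error terms in the next section will be bounded using the function
\[
\delta=|\bx^\perp|+ur+\eps r^2
\]
on $M_\tau$. For instance \eqref{eq:ambient} gives
\begin{equation}\label{eq:delta}
|\bx-\Pi\bx|+|R\bx^\top-J_\theta\bx|\leq C\delta .
\end{equation}
The next lemma is all that we need to know about the neck region, where $u\neq0$.

\begin{lemma}\label{lem:hardy}
If Condition \eqref{cond} holds at time $\tau$, then $\int_{M_\tau}\delta^2\rho\leq C\cE$.
\end{lemma}

\begin{proof}
We only have to bound $\int u^2r^2\rho$. Fix a smooth function $w(r)$ with $w=r^2$ for $r\leq1$ and $w=-1$ for $r\geq3$. Let $h=u^2w$ and $Y=h\bx$. Since $u$ is homogeneous of degree zero,
\[
\Div_{M_\tau}Y=2h+Dh(\bx^\top)=u^2(2w+rw')-Dh(\bx^\perp).
\]
So \eqref{eq:div} reads
\[
\int_{M_\tau}u^2\big(2w+rw'-\tfrac12r^2w\big)\rho=\int_{M_\tau}\big(Dh(\bx^\perp)-h\ip{\phi}{\bx^\perp}\big)\rho .
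\]
The bracket on the left equals $4r^2-\frac12r^4$ for $r\leq1$ and $\frac12r^2-2$ for $r\geq3$. In both ranges it is at least $\frac14r^2$, and in between $u=0$ on $M_\tau$. On the right,
\[
Dh(\bx^\perp)=2uw\,Du(\bx^\perp)+u^2r^{-1}w'|\bx^\perp|^2,
\]
where $|Du|\leq C/r$, $|w|\leq C\min(1,r^2)$ and $|w'|\leq Cr$. Hence
\[
\int_{M_\tau}u^2r^2\rho\leq C\int_{M_\tau}\big(ur+|\bx^\perp|+|\phi|\big)|\bx^\perp|\rho,
\]
and we absorb the first term on the right by Young's inequality.
\end{proof}

\section{Almost monotonicity}\label{sec:mono}

In this section we show that $\Phi'\leq C\cE$ whenever Condition \eqref{cond} holds.

\subsection{The Hopf projection}
A function $\psi(\bx,\theta)$ gives a function on $M_\tau$ when we substitute the Lagrangian angle for $\theta$. We write its differential on $M_\tau$ as
\[
\rd\psi=\rd'\psi+\psi_\theta\,\rd\theta,
\]
where $\rd'\psi$ is the restriction to $TM_\tau$ of the derivative $D\psi$ in $\bx$, and $\psi_\theta=\partial\psi/\partial\theta$. For $K\in\su$ and $\bx\neq\bOh$ let
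\[
q_K(\bx,\theta)=r^{-2}\ip{K\bx}{J_\theta\bx}.
\]
This function is constant on each Lagrangian plane of angle $\theta$ through the origin. The next lemma is a quantitative version of that fact. From now on constants may depend on the elements of $\su$ involved, of which only finitely many will be used.

\begin{lemma}\label{lem:hopf}
If $\psi=q_K$ or $\psi=\chi_jq_K$, then on $M_\tau\setminus\{\bOh\}$ we have
\[
|\psi|+|\psi_\theta|+r|\rd'\psi|\leq C\qquad\text{and}\qquad r^2|\rd'\psi|\leq C\delta .
\]
\end{lemma}

\begin{proof}
The first bound, and the bound $|D\psi|\leq C/r$, follow from homogeneity. Since $r^2|D\chi_j|\leq Cur\leq C\delta$, it is enough to prove the second bound for $q=q_K$. By \eqref{eq:sym},
\begin{equation}\label{eq:Dg}
D(r^2q)(\xi)=2\ip{K\bx}{J_\theta\xi}.
\end{equation}
This vanishes for $\xi=J_\theta\bx$, as does $D(r^2)(\xi)$, so $Dq(J_\theta\bx)=0$. Also $Dq(\bx)=0$ by homogeneity. The tangent vectors $\bx^\top$ and $R\bx^\top$ are orthogonal and of equal length, and by \eqref{eq:delta} they are within $C\delta$ of $\bx$ and $J_\theta\bx$ respectively. Therefore
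\[
|\bx^\top|\,|\rd'q|\leq|Dq(\bx^\top)|+|Dq(R\bx^\top)|\leq C\delta/r .
\]
Adding the trivial bound $|\bx^\perp|\,|\rd'q|\leq C\delta/r$ gives $r|\rd'q|\leq C\delta/r$.
\end{proof}

\subsection{The torque estimate}
The Cauchy--Schwarz inequality bounds the following integral by $C\cE^{1/2}$. The improvement to $C\cE$ is the main step of the paper.

\begin{prop}\label{prop:torque}
Let $K,K'\in\su$ and $\psi=\chi_jq_{K'}$. If Condition \eqref{cond} holds at time $\tau$, then
\[
\Big|\int_{M_\tau}\psi\ip{\phi}{K\bx}\rho\,\Big|\leq C\cE .
\]
\end{prop}

\begin{proof}
Write $M=M_\tau$, $q=q_K$ and $g=r^2q$. We first express the integral in terms of a Jacobian. The field $Y=\psi K\bx$ is Lipschitz on $M$ and $K$ is skew, so \eqref{eq:div} gives
\[
\int_M\psi\ip{\phi}{K\bx}\rho=-\int_M\ip{\nabla\psi}{K\bx}\rho .
\]
By \eqref{eq:Dg} and \eqref{eq:ambient}, $\rd'g(\xi)=2\ip{K\bx}{R\xi}+O(\eps r^2)$ for unit tangent vectors $\xi$. Hence
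\[
(\rd\psi\wedge\rd'g)(e_1,e_2)=-2\ip{\nabla\psi}{K\bx}+O(\eps r^2|\nabla\psi|).
\]
Lemma~\ref{lem:hopf} shows that $\eps r^2|\nabla\psi|\leq C(\eps r+\delta|\nabla\theta|)$, and also that
\[
\rd\psi\wedge(\rd g-\rd'g)=r^2q_\theta\,\rd'\psi\wedge\rd\theta=O(\delta|\nabla\theta|).
\]
By Lemma~\ref{lem:hardy} the Gaussian integrals of these errors are $O(\cE)$. Therefore
\begin{equation}\label{eq:jacobian}
\int_M\psi\ip{\phi}{K\bx}\rho=\frac12\int_M\rho\,\rd\psi\wedge\rd g+O(\cE).
\end{equation}

Now let $G=(4+r^2)\rho$. Since $\rho\,\rd(r^2)=-4\,\rd\rho$, for any constant $c$ we have $\rho\,\rd g=(G-4c)\,\rd q-4\,\rd\big((\rho-c)q\big)$, and so
\begin{equation}\label{eq:exact}
\rho\,\rd\psi\wedge\rd g=(G-4c)\,\rd\psi\wedge\rd q+4\,\rd\big((\rho-c)\,q\,\rd\psi\big).
\end{equation}
Let $s\in(1,2)$ be a regular value of $r$ on $M$. Then $\gamma_s=\partial(M\cap\{r<s\})$ is a finite union of closed curves. We integrate \eqref{eq:exact} with $c=1$ over $\{r<s\}$ and with $c=0$ over $\{r>s\}$. The finitely many points of $M$ lying over the origin give no boundary term, because $(\rho-1)q\,\rd\psi$ tends to zero there. Stokes' theorem gives
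\begin{equation}\label{eq:stokes}
\int_M\rho\,\rd\psi\wedge\rd g=\int_M\big(G-4\cdot\mathbf 1_{\{r<s\}}\big)\,\rd\psi\wedge\rd q-4\int_{\gamma_s}q\,\rd\psi .
\end{equation}

Consider the first term on the right. We have $G=4+O(r^4)$ near the origin, so $|G-4\cdot\mathbf 1_{\{r<s\}}|\leq C\min(r^4,r^2)\rho$ everywhere. Since $\rd\theta\wedge\rd\theta=0$, Lemma~\ref{lem:hopf} gives
\[
|\rd\psi\wedge\rd q|\leq C\big(r^{-4}\delta^2+r^{-2}\delta|\nabla\theta|\big).
\]
So this term is bounded by $C\int_M(\delta^2+\delta|\nabla\theta|)\rho\leq C\cE$.

In the second term we may subtract a constant from $q$ on each component of $\gamma_s$, because $\rd\psi$ integrates to zero around a closed curve. Subtracting a value that $q$ takes on that component, we obtain
\[
\Big|\int_{\gamma_s}q\,\rd\psi\Big|\leq\ell(s)^2,\qquad\text{where }\ell(s)=\int_{\gamma_s}\big(|\nabla q|+|\nabla\psi|\big).
\]
By the coarea formula, $|\nabla r|\leq1$, the area bound, and Lemmas~\ref{lem:hopf} and~\ref{lem:hardy},
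\[
\int_1^2\ell(s)\,ds\leq C\int_{M\cap\{1<r<2\}}\big(\delta+|\nabla\theta|\big)\leq C\cE^{1/2}.
\]
We can thus choose the regular value $s$ so that $\ell(s)^2\leq C\cE$. The result now follows from \eqref{eq:jacobian} and \eqref{eq:stokes}.
\end{proof}

\subsection{Evolution of the distance}

\begin{prop}\label{prop:mono}
At all times $\Phi'\leq C(\cE+\cE^{1/2})$. At times when Condition \eqref{cond} holds, $\Phi'\leq C\cE$.
\end{prop}

\begin{proof}
Let $\zeta=\ip{Z}{\cdot}$ be the $1$-form dual to $Z$. Since $\rd\rho=-\frac12\rho\ip{\bx}{\cdot}$, we have $2(\zeta\wedge\rd\rho)(e_1,e_2)=\ip{Z}{R\bx^\top}\rho$, and so
\[
\Phi=\int_{M_\tau}r^2\rho-2\int_{M_\tau}\zeta\wedge\rd\rho .
\]
For the first integral, \eqref{eq:ddt} and $\ip{\bv}{\phi}\geq-C\eps^2$ give
\begin{equation}\label{eq:r2}
\frac{d}{d\tau}\int_{M_\tau}r^2\rho=\int_{M_\tau}\big(2\ip{\bx^\perp}{\bv}-r^2\ip{\bv}{\phi}\big)\rho\leq C\cE .
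\end{equation}
The form $\zeta\wedge\rd\rho$ is $C^1$ on $\RR^N$, since its coefficients are $\rho$ times functions that are homogeneous of degree two and smooth away from $\bOh$. By Cartan's formula,
\begin{align*}
2\frac{d}{d\tau}\int_{M_\tau}\zeta\wedge\rd\rho&=2\int_{M_\tau}(\rd\zeta\wedge\rd\rho)(\bv,e_1,e_2)\\
&=\int_{M_\tau}\big(\rd\zeta(\bv,R\bx^\top)-\ip{\bx^\perp}{\bv}\,\rd\zeta(e_1,e_2)\big)\rho .
\end{align*}
As $\rd\zeta$ is bounded, we conclude that
\begin{equation}\label{eq:Phi'}
\Phi'\leq C\cE-\int_{M_\tau}\rd\zeta(\bv,R\bx^\top)\rho .
\end{equation}
The first assertion follows by the Cauchy--Schwarz inequality.

Now assume \eqref{cond}. From the definition of $Z$,
\[
\rd\zeta(\xi,\xi')=-2\sum_j\chi_j\ip{\xi}{A_j\xi'}+O(u|\xi||\xi'|).
\]
By \eqref{eq:expand} we have $\sum_aq_{K_a}K_a\bx=r^{-2}|\Pi\bx|^2J_\theta\bx$, which differs from $J_\theta\bx$ by at most $|\bx-\Pi\bx|$. So \eqref{eq:delta} gives $R\bx^\top=\sum_aq_{K_a}K_a\bx+O(\delta)$. Together with $\bv=\phi+O(\eps)$ this yields
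\[
-\rd\zeta(\bv,R\bx^\top)=2\sum_{j,a}\chi_jq_{K_a}\ip{\phi}{A_jK_a\bx}+O(\delta|\bv|+\eps r).
\]
By Lemma~\ref{lem:hardy} the error contributes $O(\cE)$ to \eqref{eq:Phi'}. Each product $A_jK_a$ has the form $c\,\Pi+K$ with $c\in\RR$ and $K\in\su$. The part $c\,\Pi$ contributes $O(\cE)$, since $\phi$ is normal and hence $|\ip{\phi}{\Pi\bx}|\leq C\delta|\phi|$. The part $K$ contributes $O(\cE)$ by Proposition~\ref{prop:torque}.
\end{proof}

\section{Uniqueness of tangent flows}\label{sec:unique}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
We first show that $\Phi(\tau)\to0$. Take $c_0,s_0$ from Lemma~\ref{lem:clear} and $C$ from Proposition~\ref{prop:mono}, and set
\[
I_n=\int_{\tau_n}^\infty\cE\,d\tau,\qquad\beta_n=\Phi(\tau_n)+C\big(I_n+I_n^{1/2}\big).
\]
By Lemma~\ref{lem:energy} and \eqref{eq:start} we have $\beta_n\to0$. Let $n$ be so large that $\beta_n\leq c_0$ and Lemma~\ref{lem:clear} applies for $\tau\geq\tau_n$. We claim that $\Phi\leq\beta_n$ on $[\tau_n,\tau_n+ms_0]$ for every integer $m\geq1$.

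For $m=1$ this follows from the first estimate of Proposition~\ref{prop:mono}, since $\int_{\tau_n}^{\tau_n+s_0}\cE^{1/2}\,d\tau\leq I_n^{1/2}$. If the claim holds for $m$, then Lemma~\ref{lem:clear} gives Condition \eqref{cond} on $[\tau_n+s_0,\tau_n+(m+1)s_0]$. Integrating the first estimate over $[\tau_n,\tau_n+s_0]$ and the second one after that, we get the claim for $m+1$. Thus $\sup_{\tau\geq\tau_n}\Phi\leq\beta_n$, and so $\Phi(\tau)\to0$.

Let $\mu_t$ be any tangent flow. By Lemma~\ref{lem:mass}, $\mu_{-1}$ is supported in $V$. Hence $\bx^\perp=0$ almost everywhere, and by (T1) $\mu_{-1}$ is a stationary integral varifold. A stationary varifold supported in a connected smooth surface has constant density there \cite[Theorem 41.1]{SimonGMT}. Applying this to each $P_j\setminus\{\bOh\}$, we find that $\mu_t=\sum m_j'P_j$ for all $t<0$, with integers $m_j'\geq0$.

It remains to identify the multiplicities. The function
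\[
\tau\mapsto\frac1{16\pi}\int_{M_\tau}\chi_jr^2\rho
\]
is bounded and continuous, and it tends to $m_j'$ along the sequence defining $\mu_t$. By (T1) all its limit points as $\tau\to\infty$ arise in this way, so they are integers. They form a connected set, which contains $m_j$ by \eqref{eq:hyp}. Therefore $m_j'=m_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let the given tangent flow be $V=P_1\cup\dots\cup P_k$. The planes pass through $\bOh$ by (T1). By (T2) there are $\tau_n\to\infty$ such that $M_{\tau_n}\to V$ smoothly, with one sheet, on compact subsets of $\RR^N\setminus\{\bOh\}$. Each $P_j\setminus\{\bOh\}$ is connected, so along a subsequence the orientations converge to an orientation of each $P_j$. The area ratio bound shows that no area concentrates at $\bOh$. So \eqref{eq:hyp} holds with all $m_j=1$, and Theorem~\ref{thm:mult} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SL}]
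By Lemma~\ref{lem:energy}, $\int_{M_\tau}|e^{i\theta}-e^{i\theta_0}|^2\rho\to0$ as $\tau\to\infty$. By (T1) there are $\tau_n\to\infty$ such that $M_{\tau_n}$ converges as varifolds to the given tangent flow $\sum m_jP_j$, where the $P_j$ are distinct. A subsequence converges as oriented varifolds, and every oriented plane occurring in the limit is Lagrangian with angle $\theta_0$. This singles out one orientation of each $P_j$. It also shows that the $P_j$ are distinct complex lines for $J_{\theta_0}$, so they are pairwise transverse. Theorem~\ref{thm:mult} now applies.
\end{proof}

\section{The flow in \texorpdfstring{$\CC^2$}{C2}}\label{sec:C2}

Finally let $L_t$ be a smooth zero Maslov flow in $\CC^2$, not necessarily compact, whose immersion is proper over compact time intervals. As in \cite{LSS}, assume that the area ratios and the Lagrangian angle are uniformly bounded. Then \eqref{eq:Huisken} holds, and the arguments above apply with $N=4$ and $\nu=0$ once the integrations by parts are justified.

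To do this, insert a factor $\eta^2$ in each integral, where $\eta$ is a cutoff function equal to $1$ on $B_\Lambda(\bOh)$, supported in $B_{2\Lambda}(\bOh)$, with $|D\eta|\leq C/\Lambda$. In \eqref{eq:ftheta} the new terms are bounded by $C\Lambda^{-1}\int\eta(|\phi|+|\nabla\theta|)\rho$. For $f=1+\theta^2$ they can be absorbed at the cost of $C\Lambda^{-2}$. Integrating over finite time intervals and letting $\Lambda\to\infty$ gives $\int^\infty\cE\,d\tau<\infty$.

In the rest of Lemma~\ref{lem:energy}, in Lemma~\ref{lem:hardy}, and in Propositions~\ref{prop:torque} and~\ref{prop:mono}, the terms containing $D\eta$ are bounded by
\[
\frac C\Lambda\int_{M_\tau}(1+r^2)\big(1+|\phi|+|\nabla\theta|\big)\rho\leq\frac C\Lambda\big(1+\cE^{1/2}\big).
\]
As $\Lambda\to\infty$ this tends to zero for almost every $\tau$, and locally in $L^1(d\tau)$. The term $-r^2|\phi|^2$ in \eqref{eq:r2} is discarded before taking the limit, and dominated convergence applies to the remaining terms. So Lemma~\ref{lem:hardy} and Proposition~\ref{prop:torque} hold for almost every $\tau$, and Proposition~\ref{prop:mono} holds after integration over any finite time interval. This is all that Section~\ref{sec:unique} uses. Theorems~\ref{thm:main} and~\ref{thm:mult} and Corollary~\ref{cor:SL} therefore hold in this setting as well.

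\end{document}
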